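\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vn}[1]{\lVert #1\rVert_{\mathcal V}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
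\DeclareMathOperator{\divg}{div}

\begin{document}

\title[The critical KPZ process solves the KPZ equation]
{The critical $(2+1)$-dimensional KPZ process solves the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{KPZ equation, stochastic heat flow, Boltzmann--Gibbs principle, renormalization}
\subjclass[2020]{60H15, 60H17, 35R60}

\begin{abstract}
When the coupling in the $(2+1)$-dimensional KPZ equation is weakened logarithmically with the mollification scale, the solutions have a Gaussian limit below a critical point. At the critical point, a non-Gaussian process $H$ was recently constructed as a renormalized logarithm of the stochastic heat flow. That construction passes through the Cole--Hopf transform and does not give an equation for $H$. In this article we show that $H$ solves the KPZ equation. If $H^\delta$ is a spatial mollification of $H$, then $|\nabla H^\delta|^2$ converges after the subtraction of a deterministic constant, and with this definition of the nonlinearity the equation holds with no noise term. The strength of the noise survives only in the counterterm. In particular, $\nabla H$ is a random solution of the unforced viscous Burgers equation, and it is nonzero even when started from zero. The proof rests on a second-order Boltzmann--Gibbs principle, which we obtain by renormalizing local observables, without using an invariant measure.
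\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
The KPZ equation \cite{KPZ86} on the plane is the formal stochastic PDE
\begin{equation}\label{eq:KPZ}
\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\dot W,\qquad t>0,\ x\in\R^2,
\end{equation}
where $\dot W$ is a space-time white noise. Solutions are expected to be distributions, so the square of the gradient has no evident meaning. Chatterjee and Dunlap \cite{CD20} proposed to mollify the noise at a scale $\eps$ and to weaken the coupling logarithmically. In the normalization \eqref{eq:KPZ}, this means taking $\beta^2=\theta/|\log\eps|$. Working on the torus with $\theta$ small, they proved that $|\log\eps|^{1/2}(h-\E h)$ is tight. On the plane the limit turned out to be Gaussian, and to solve a linear equation, for every $\theta<2\pi$ \cite{CSZ20,Gu20}.

In the critical window $\theta=2\pi+O(|\log\eps|^{-1})$, the normalized exponential of $h$ converges to a random measure, given by the \emph{critical stochastic heat flow} $\sZ^\vt_{s,t}(\dif y,\dif x)$ \cite{CSZ23,Tsa24}. The parameter $\vt\in\R$ records the position in the window. This measure is singular, but it was shown recently in \cite{BCC26} that it has a renormalized logarithm. The result is a non-Gaussian distribution-valued process, called the \emph{critical 2D KPZ process}. We ask whether it is a solution of \eqref{eq:KPZ} in a sense that can be read off from the process itself.

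To state the answer we need some notation. Let $P_t=\e^{t\Delta/2}$, with kernel $p_t$. Fix $\vt\in\R$ and a bounded continuous function $h_0$ on $\R^2$, and put
\[
Z_t(\dif x)=\int \e^{h_0(y)}\,\sZ^\vt_{0,t}(\dif y,\dif x),\qquad h^r(t,x)=\log P_{r^2}Z_t(x).
\]
Let $\kappa_r$ be the value of $\E h^r(1,0)$ when $h_0=0$. For $t>0$ and $\varphi\in\mathcal C_c^\infty(\R^2)$, define
\begin{equation}\label{eq:Hdef}
H_t(\varphi)=\lim_{r\downarrow0}\int (h^r(t,x)-\kappa_r)\varphi(x)\,\dif x\qquad\text{in }L^2(\mathbf P).
\end{equation}
The authors of \cite{BCC26} center separately at each time, so $H$ differs from their process by a deterministic function of $t$, which does not depend on $h_0$. The existence of the limit with our centering is part of Corollary~\ref{cor:H}.

Call a function on $\R^2$ \emph{symmetric} if it is invariant under rotation by a quarter turn. Let $\rho$ be smooth, symmetric and supported in the unit disc, with $\int\rho=1$. Put $\rho^\delta=\delta^{-2}\rho(\cdot/\delta)$ and $H^\delta(t,\cdot)=\rho^\delta*H_t$. Our first main result is the following.

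\begin{thm}\label{thm:main}
There are deterministic constants $C_\delta=C_\delta^\vt$, depending only on $\delta$, $\vt$ and $\rho$, such that for every bounded continuous $h_0$, all $0<s<t$ and all $\varphi\in\mathcal C_c^\infty(\R^2)$, the limit
\[
\mathscr N_{s,t}(\varphi)=\lim_{\delta\downarrow0}\int_s^t\!\!\int\bigl(|\nabla H^\delta(u,x)|^2-C_\delta\bigr)\varphi(x)\,\dif x\,\dif u
\]
exists in $L^2(\mathbf P)$, and almost surely
\begin{equation}\label{eq:main}
H_t(\varphi)-H_s(\varphi)=\frac12\int_s^tH_u(\Delta\varphi)\,\dif u+\frac12\mathscr N_{s,t}(\varphi).
\end{equation}
In particular, $\mathscr N$ does not depend on $\rho$.
\end{thm}

\begin{rem}
No noise appears in \eqref{eq:main}. The term $\beta\dot W$ does vanish as $\eps\to0$, but this does not explain the theorem. We remove the mollification of the noise first and regularize the nonlinearity only afterwards. The scales below $\delta$ could therefore leave behind a noise, an extra viscosity or a random counterterm, and the theorem says that they leave only a constant. Since $|\nabla H^\delta|^2$ is of order $\delta^{-2}$ up to logarithms, this is a statement about the local statistics of $H$ to relative accuracy about $\delta^2$. The natural small parameter of the problem is only $|\log\delta|^{-1}$.
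\end{rem}

Our second theorem shows that the square is not special. For example, it applies to $F(p)=\sqrt{1+|p|^2}$, the rate of growth in the normal direction from which \eqref{eq:KPZ} was first derived. Theorem~\ref{thm:main} is the case $F(p)=|p|^2$, with $C_\delta=\delta^{-2}c_\delta$.

\begin{thm}\label{thm:F}
Let $F\in\mathcal C^3(\R^2)$ be symmetric, with bounded second and third derivatives. There are constants $c_\delta\to F(0)$, depending only on $\delta$, $\vt$, $\rho$ and $F$, such that for all $h_0,s,t,\varphi$ as above,
\[
\int_s^t\!\!\int\frac{F(\delta\nabla H^\delta(u,x))-c_\delta}{\delta^2}\,\varphi(x)\,\dif x\,\dif u
\ \longrightarrow\ \frac{\Delta F(0)}{4}\Bigl(2H_t(\varphi)-2H_s(\varphi)-\int_s^tH_u(\Delta\varphi)\,\dif u\Bigr)
\]
in $L^2(\mathbf P)$ as $\delta\downarrow0$.
\end{thm}

The parameter $\vt$ has not disappeared from the equation. It is encoded in the counterterm.

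\begin{cor}\label{cor:C}
As $\delta\downarrow0$ we have $C_\delta\to\infty$ and $\delta^2C_\delta\to0$. If $\vt\ne\vt'$, then $C^\vt_\delta-C^{\vt'}_\delta$ is unbounded.
\end{cor}

The counterterm drops out when we differentiate in space, which gives the following.

\begin{cor}\label{cor:burgers}
The process $v=\nabla H$ solves the unforced viscous Burgers equation, in the sense that for $0<s<t$ and $\psi\in\mathcal C_c^\infty(\R^2;\R^2)$,
\[
v_t(\psi)-v_s(\psi)=\frac12\int_s^tv_u(\Delta\psi)\,\dif u-\frac12\lim_{\delta\downarrow0}\int_s^t\!\!\int|\rho^\delta*v_u|^2\divg\psi\,\dif x\,\dif u,
\]
and $v_t(\psi)\to(\nabla h_0)(\psi)$ as $t\downarrow0$. Both limits hold in $L^2(\mathbf P)$. Different values of $\vt$ give solutions with different laws. If $h_0=0$, then $v_t\neq0$ almost surely for each $t>0$.
\end{cor}

\begin{rem}
We do not prove a uniqueness theorem. The equation cannot determine the law of $H$ by itself, even with $C_\delta$ prescribed, because it remains true after conditioning on an event of positive probability. A characterization would need a further condition, such as a Markov property. Our methods also say nothing about the large-scale behavior of $H$, where the strong coupling exponents should appear.
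\end{rem}

Approximating $H$ near the scale $\delta$ by a Gaussian field suggests the size of the counterterm. Our estimates lose a power of the logarithm and do not confirm it.

\begin{conjecture}
As $\delta\downarrow0$, we have $\delta^2|\log\delta|\,C_\delta\to2\pi\|\rho\|_{L^2}^2$.
\end{conjecture}

\subsection{Comparison with the literature}
In $1+1$ dimensions, the Cole--Hopf solution \cite{BG97} was known long before it was shown to satisfy an equation. This was done pathwise by Hairer \cite{Hai13}, and through the notion of energy solution by Gon\c calves and Jara \cite{GJ14}; see \cite{GP18} for uniqueness. Our definition of $\mathscr N$ is the one used for energy solutions, and Theorem~\ref{thm:BG} below is an analogue of the second-order Boltzmann--Gibbs principle of \cite{GJ14}. The proof in \cite{GJ14} relies on explicit invariant measures. So does the analysis of the anisotropic KPZ equation in \cite{CET23}, where the limit is Gaussian. No such measure is known here.

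The closest earlier work is \cite{BCC26}. It constructs $H$, identifies it as the limit of polymer free energies, and shows that it is neither Gaussian nor a signed measure. The preprints \cite{Uni1,Uni2} concern the convergence to $H$ of growth equations with other microscopic nonlinearities. Martingale problems for the linear object $Z$ are given in \cite{Nak25,CheYT}. To our knowledge, no equation for $H$ itself was known. Since the stochastic heat flow is a black noise \cite{GT25}, one could not expect an equation driven by a white noise. Corollary~\ref{cor:burgers} is reminiscent of the non-uniqueness found for the Navier--Stokes equations at critical regularity in \cite{CP25}, although our solutions are random and are not smooth at positive times.

From the literature we take the moment bounds of \cite{GQT21,Tsa24,LZ24}. We also use the observation of Liu and Xie \cite{LX26} that the Gaussian convexity theorem of Chen \cite{Che23} controls negative moments. Decompositions of the flow into geometric time blocks are central to \cite{GT26,BCC26}. The scheme of iterating a rescaled evolution while removing finitely many slow modes comes from the renormalization group, as in \cite{BKL94,Kup16}.

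\subsection{Proof strategy}
Consider a function $U$ of the solution near a point, viewed at a scale $r$. Its conditional expectation, given the flow up to a time $K^2r^2$ earlier, is a function $\sR U$ of the solution viewed at the scale $Kr$. The difference $U-\sR U$ is a martingale increment with short-range spatial correlations, so its space-time average gains a factor $r^2$.

At small scales the flow is close to the heat flow. After one step the solution is therefore a quadratic polynomial up to an error $K^{-3}$. It follows that $\sR$ contracts by almost $K^{-3}$ on those $U$ whose expansion at the constant solution vanishes to second order. For symmetric $U$ there are two coefficients in the way, those of $|\nabla h|^2$ and $\Delta h$. At every step we remove them by subtracting a time increment and a Laplacian of the mollified height, and both of these can be moved onto the test function. Since the contraction beats $K^{-2}$, the errors are summable even after division by $\delta^2$. The closeness to the heat flow is only logarithmic, but it is used once at each of about $|\log\delta|$ scales, and this is how we gain a power of $\delta$.

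To run the iteration we need a norm on observables that allows for rough, unbounded and very uneven initial data. We must also show that $\nabla H^\delta$, which involves all scales below $\delta$, depends smoothly on the past. This follows from a first-order version of the same contraction.

\subsection{Organization of the paper}
Section~\ref{sec:SHF} collects facts about the stochastic heat flow, and Section~\ref{sec:states} describes its action on rough initial data. The contraction estimate is in Section~\ref{sec:RG}. We use it to bound spatial averages in Section~\ref{sec:first} and space-time averages in Section~\ref{sec:BG}. The main results are proved in Section~\ref{sec:proof}. Three moment computations are deferred to Section~\ref{sec:tech}.

\section{The stochastic heat flow}\label{sec:SHF}
We write $\|\cdot\|_n$ for the norm of $L^n(\mathbf P)$, and $C,c$ for positive constants that may change from line to line. Squares have sides parallel to the axes. We normalize $\vt$ as in \cite{Tsa24}, and use the following known facts.

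\begin{enumerate}[label=(Z\arabic*),leftmargin=2.6em]
\item\label{Z1} \cite{CM24,Tsa24} The process $\sZ_{s,t}$ of locally finite measures on $\R^2\times\R^2$ is continuous, has independent increments, and has mean $p_{t-s}(x-y)\,\dif y\,\dif x$. For $s<t<u$, the measure $\iint\sZ_{s,t}(\dif y,\dif z)p_a(z-z')\sZ_{t,u}(\dif z',\dif x)$ converges vaguely in probability to $\sZ_{s,u}$ as $a\downarrow0$. We let $\cF_t$ be generated by the flow up to time $t$.

\item\label{Z2} \cite{GQT21,Tsa24} The flow is the limit, in law and in the sense of moments, of the fundamental solution of the It\^o equation $\partial_tZ=\frac12\Delta Z+\beta_\eps Z\dot W^\eps$, where $\dot W$ is mollified in space with a compactly supported kernel. Its law is therefore invariant under translations, rotations and time reversal. Measuring space in units of $r$ and time in units of $r^2$ changes $\vt$ to $\vt+2\log r$. By the shear invariance of $\dot W^\eps$, the law of $\sZ_{0,t}(\dif y,\dif x)/p_t(x-y)$ is invariant under separate translations of $x$ and $y$.

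\item\label{Z3} \cite[Section 8]{GQT21}, \cite[Section 2.1]{Tsa24} For each $n$ there is a self-adjoint semigroup $\mathcal Q_t$ on $L^2(\R^{2n})$, whose kernel is nonnegative and increasing in $\vt$, such that
\[
\E\,\sZ_{0,t}(f\otimes g)^n=\langle f^{\otimes n},\mathcal Q_tg^{\otimes n}\rangle,\qquad f,g\in L^2(\R^2).
\]
The operator $\mathcal Q_t-P_t^{\otimes n}$ is a sum of diagrams, and for small $t$ those with $k\geq1$ collision intervals have total norm at most $(C/|\log t|)^k$. Thus $\|\mathcal Q_t-P_t^{\otimes n}\|_{L^2\to L^2}\to0$ as $t\downarrow0$. For $n=2$,
\begin{equation}\label{eq:var}
\Var\sZ_{0,t}(f\otimes g)=4\pi\!\!\int\limits_{s_1+s_2+s_3=t}\!\!\mathsf j(s_2)\iint(P_{s_1}f)^2(z)\,p_{s_2/2}(z-z')\,(P_{s_3}g)^2(z')\,\dif z\,\dif z'\,\dif s,
\end{equation}
where $\mathsf j(s)=\int_0^\infty \e^{\vt u}s^{u-1}\Gamma(u)^{-1}\,\dif u$.

\item\label{Z4} \cite[Theorem 1.2]{LZ24} For fixed $n$, $t$ and $\vt$, and a square $I$ of side $\ell\le1$, the $n$th moment of $\sZ_{0,t}(\R^2\times I)/|I|$ is at most $C(1+|\log\ell|)^C$.
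\end{enumerate}

The next lemma is the argument of \cite{LX26}, in the form that we need.

\begin{lem}\label{lem:neg}
Let $X=\sZ_{0,t}(f\otimes g)$ with nonzero $f,g\ge0$ in $L^2$, or let $X$ be a nonzero $L^2(\mathbf P)$ limit of such variables. Then for $p\ge1$,
\[
\|X^{-1}\|_p\le(\E X)^{-1}\bigl(\|X\|_2/\E X\bigr)^{p+1}.
\]
\end{lem}
\begin{proof}
Suppose first that $\log X$ is a convex function of a Gaussian vector and that $\E X=1$. By \cite{Che23}, the function $\Psi(\lambda)=\lambda^{-1}\log\E X^\lambda$ is convex on $\R$. Since $\Psi(1)=0$, we get $\Psi(-p)\ge-(p+1)\Psi(2)$, which is the claim. This applies to the conditional expectation of the mollified solution given finitely many coordinates of $\dot W$, because it is a positive mixture of exponentials of linear functions. By Fatou's lemma, the inequality passes to limits in law along which the first two moments converge.
\end{proof}

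We also need a version of \ref{Z4} with both endpoints localized. It is proved in Section~\ref{sec:twosided}.

\begin{lem}\label{lem:two}
Fix $n\ge2$, $a>0$ and $\vt_0\in\R$. For $\vt\le\vt_0$, $\tau\in[\frac34,\frac54]$ and squares $I,J$ of sides $\ell_I,\ell_J\le1$,
\[
\|\sZ^\vt_{0,\tau}(I\times J)\|_n\le C|I||J|(\ell_I\ell_J)^{-a}\,\e^{-\dist(I,J)^2/(2\tau)}.
\]
\end{lem}

\section{Rough initial data}\label{sec:states}
From now on $p=10^5$ and $\sigma=10^{-9}$. A \emph{cell} is a square $Q=z_Q+[-\frac12,\frac12)^2$ with $z_Q\in\mathbf Z^2$. For a locally finite signed measure $\nu$, let $\nu_j$ be the function obtained by averaging $\nu$ over the dyadic subsquares of side $2^{-j}$ of the cells. Define
\[
|\nu|_Q=\sum_{j\ge0}2^{-\sigma j/4}\|\nu_j\|_{L^2(Q)},\qquad \vn{\nu}=\sum_Q\e^{-|z_Q|^2/8}|\nu|_Q,\qquad m(\nu)=\sum_Q\e^{-|z_Q|^2}\nu(Q).
\]
A \emph{state} is a nonzero positive measure $Z$ with $\vn{Z}<\infty$, and $\cV$ is the linear span of the states. We identify functions with measures, so the constant $1$ is a state and $\cV$ contains the polynomials. The ratio
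\[
N(Z)=\vn{Z}/m(Z)\ge1
\]
measures how rough or uneven a state is. On a line segment of states it is largest at an endpoint.

For bounded $f$, put $Tf(\dif x)=\int f(y)\sZ^{\vt'}_{0,\tau}(\dif y,\dif x)$. In Section~\ref{sec:step} we extend $T$ to a positive linear map on $\cV$, defined almost surely for each input, and check that $Z_t$ evolves by these maps. A \emph{step} with zoom $K\ge8$, duration $\tau\in[\frac34,\frac54]$, offset $|x|\le1$ and parameter $\vt'$ is the random map $\sT$ below, and $\sP$ is its mean:
\[
\sT\nu=(T\nu)(x+\cdot/K),\qquad \sP\nu=(P_\tau\nu)(x+\cdot/K).
\]
Measures are rescaled as densities, so that $\sP1=1$. Put $\gamma=(1+|\vt'|)^{-\sigma/2}$. Until Section~\ref{sec:sym}, constants depend only on an upper bound for $\vt'$. In particular, they do not depend on $K$.

\begin{lem}\label{lem:step}
Let $\nu\in\cV$, and let $Z$ be a state with $m(Z)=1$.
\begin{enumerate}[label=\textup{(\alph*)}]
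\item For $s\in[\frac34,2]$ and $k\le3$, we have $|\nabla^kP_s\nu(u)|\le C\e^{|u|^2}\vn{\nu}$. Also $P_sZ(u)\ge c$ for $|u|\le2$.
\item $\vn{\sP\nu}\le C\vn{\nu}$ and $\bigl\|\vn{\sT\nu-\sP\nu}\bigr\|_p\le CK\gamma\vn{\nu}$.
\item $\bigl\|\vn{\sT Z}\bigr\|_p\le C(1+K\gamma)N(Z)^{7/8}$ and $\|m(\sT Z)^{-1}\|_p\le C(1+K\gamma)^{p+1}N(Z)^{1/1000}$.
\end{enumerate}
\end{lem}

The important feature of (c) is that $\frac78+\frac1{1000}<1$, so that a step improves a bad state. The second lemma says that distant regions evolve almost independently.

\begin{lem}\label{lem:local}
Let $y\in\R^2$. There is a coupling of $T$ with two copies $T'$ and $T''$, which are independent of each other, such that for every state $Z$ and every zoom and offset,
\[
\bigl\|\vn{\sT Z-\sT'Z}\bigr\|_{16}\le CK\e^{-c|y|^2}\vn{Z}.
\]
The same bound holds for $T''$ after the origin is moved to $y$.
\end{lem}

Both lemmas are proved in Section~\ref{sec:tech}.

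\section{Renormalization of observables}\label{sec:RG}

\subsection{Observables}
Let $U$ map the states into a Banach space $(E,|\cdot|)$. We call $U$ \emph{smooth} if there are symmetric multilinear maps $D^nU(Z)$ on $\cV$, for $n=1,2,3$, with the following property. For any states $Z_1,\dots,Z_k$, the function $a\mapsto U(\sum a_iZ_i)$ is $\mathcal C^3$ on $[0,\infty)^k\setminus\{0\}$, with partial derivatives $D^nU(\sum a_iZ_i)[Z_{i_1},\dots,Z_{i_n}]$. For $q\in\{300,1000\}$, let $[U]_q$ be the smallest constant such that
\[
|D^nU(Z)[\nu_1,\dots,\nu_n]|\le[U]_q\,N(Z)^q\prod_{i=1}^n\frac{\vn{\nu_i}}{m(Z)},\qquad n=1,2,3.
\]
Integrating along a segment gives
\begin{equation}\label{eq:lip}
|U(Z)-U(Z')|\le[U]_q\,\bigl(N(Z)\vee N(Z')\bigr)^q\,\frac{\vn{Z-Z'}}{m(Z)\wedge m(Z')}.
\end{equation}
For example, Lemma~\ref{lem:step}(a) shows that
\[
L(Z)=\log P_1Z(0)
\]
satisfies $[L]_q\le C$.

An \emph{observable} is a smooth $U$ with $[U]_q<\infty$ and $U(\lambda Z)=U(Z)$ for all $\lambda>0$. For an observable, \eqref{eq:lip} gives
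\begin{equation}\label{eq:size}
|U(Z)-U(1)|\le C[U]_qN(Z)^{q+1},
\end{equation}
and homogeneity gives Euler's relation
\begin{equation}\label{eq:euler}
D^{n+1}U(Z)[Z,\nu_1,\dots,\nu_n]=-nD^nU(Z)[\nu_1,\dots,\nu_n],\qquad n=0,1,2.
\end{equation}
Given a step, we define $\sT^*U(Z)=U(\sT Z)$, regarded as an element of $L^8(\mathbf P;E)$. This operation can be iterated along independent steps.

\begin{lem}\label{lem:pert}
Let $U$ be smooth with $[U]_q\le1$, and let $\vn{\nu_i}\le1$. Then $\sT^*U$ is smooth, and
\begin{align}
\|U(\sT Z)-U(\sP Z)\|_8&\le CK^C\gamma\,N(Z)^{q+2},\label{eq:small}\\
\|U(\sT Z)-U(\sT'Z)\|_8&\le CK^C\e^{-c|y|^2}N(Z)^{q+2},\label{eq:loc}\\
\bigl\|D^n(\sT^*U)(1)[\nu_1,\dots,\nu_n]-D^nU(1)[\sP\nu_1,\dots,\sP\nu_n]\bigr\|_8&\le CK^C\gamma,\qquad n=1,2,\label{eq:jet}
\end{align}
where $\sT'$ is as in Lemma~\ref{lem:local}. If $K\gamma\le1$ and $m(Z)=1$, then
\begin{equation}\label{eq:crude}
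\bigl\|D^nU(\sT Z)[\sT\nu_1,\dots,\sT\nu_n]\bigr\|_{16}\le CN(Z)^{9q/10},\qquad n=1,2,3.
\end{equation}
In particular, $[\sT^*U]_q\le C$ when $K\gamma\le1$.
\end{lem}
\begin{proof}
Replacing $U$ by $U(\lambda\,\cdot)$, we may assume that $m(Z)=1$. The variable in \eqref{eq:crude} is bounded by
\[
\vn{\sT Z}^q\,m(\sT Z)^{-q-n}\prod_i\vn{\sT\nu_i}.
\]
This is a product of fewer than $p/16$ factors, each controlled in $L^p$ by Lemma~\ref{lem:step}. H\"older's inequality gives \eqref{eq:crude}, since $\frac78q+\frac{q+3}{1000}\le\frac9{10}q$. Without the assumption $K\gamma\le1$, the same bound holds with a factor $K^C$.

Since $\sT$ is linear, $a\mapsto U(\sum a_i\sT Z_i)$ is almost surely $\mathcal C^3$. Its derivatives are locally bounded in $L^{16}$, so it is $\mathcal C^3$ as a map into $L^8$. The bounds \eqref{eq:small} and \eqref{eq:loc} follow in the same way from \eqref{eq:lip}, using Lemma~\ref{lem:step}(b) and Lemma~\ref{lem:local} respectively, and the fact that $m(\sP Z)\ge c$. For \eqref{eq:jet}, move the base point from $\sT1$ to $\sP1=1$ using the bound on $D^{n+1}U$, and then replace each $\sT\nu_i$ by $\sP\nu_i$.
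\end{proof}

\subsection{The contraction estimate}
An observable is \emph{flat} if $DU(1)$ vanishes on the polynomials of degree at most two and $D^2U(1)$ vanishes on pairs of linear functions.

\begin{prop}\label{prop:contract}
There are absolute constants $C$ and $K_0$ with the following property. If $K\ge K_0$, $\vt'\le0$, and $\gamma$ is small enough in terms of $K$, then every observable satisfies
\[
[\sT^*U]_q\le CK^{-9/10}[U]_q,
\]
and every flat observable satisfies
\[
[\sT^*U]_q\le CK^{-27/10}[U]_q.
\]
\end{prop}
\begin{proof}
Let $[U]_q=1$, $m(Z)=1$ and $\vn{\nu_i}\le1$. We must bound
\[
X=D^nU(\sT Z)[\sT\nu_1,\dots,\sT\nu_n].
\]
If $N(Z)\ge K^{1/10}$, then \eqref{eq:crude} gives $\|X\|_8\le CK^{-q/100}N(Z)^q\le CK^{-3}N(Z)^q$. So suppose that $\vn{Z}\le K^{1/10}$.

Let $A$ be the event that $\vn{\sT\nu-\sP\nu}\le K^{-3}\vn{\nu}$ for each of $\nu=Z,\nu_1,\dots,\nu_n$. By Lemma~\ref{lem:step}(b), $\mathbf P(A^c)\le CK^4\gamma$. By \eqref{eq:crude} and the Cauchy--Schwarz inequality, $\|X\mathbf 1_{A^c}\|_8\le K^{-3}N(Z)^q$ if $\gamma$ is small enough. It remains to bound $X$ on $A$, which we do deterministically.

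Put $\epsilon=K^{-9/10}$. Call $\zeta\in\cV$ \emph{graded} if $\zeta=\zeta^{(1)}+\zeta^{(2)}+\zeta^{(3)}$, where $\zeta^{(1)}$ and $\zeta^{(2)}$ are homogeneous polynomials of degrees one and two and $\vn{\zeta^{(k)}}\le C\epsilon^k$. Let $\pi(\nu)=P_\tau\nu(x)$. Taylor's theorem and Lemma~\ref{lem:step}(a) show that on $A$ the measure $\sT\nu-\pi(\nu)$ is graded for each of $\nu=Z,\nu_1,\dots,\nu_n$. Also $\pi(Z)\ge c$. Therefore
\[
Y:=\frac{\sT Z}{\pi(Z)}=1+\zeta_0,\qquad \frac{\sT\nu_i}{\pi(Z)}=b_iY+\zeta_i,\qquad b_i=\frac{\pi(\nu_i)}{\pi(Z)},
\]
where $|b_i|\le C$ and $\zeta_0,\dots,\zeta_n$ are graded. By homogeneity and \eqref{eq:euler}, $X$ is a linear combination, with bounded coefficients, of terms
\[
D^kU(Y)[\zeta_{i_1},\dots,\zeta_{i_k}],\qquad 1\le k\le n.
\]
If $K_0$ is large, then $m\ge c$ and $N\le C$ on the segment from $1$ to $Y$. Each term is then $O(\epsilon^k)$, which proves the first assertion.

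If $U$ is flat and $\zeta,\zeta'$ are graded, then $DU(1)[\zeta]$ and $D^2U(1)[\zeta,\zeta']$ are $O(\epsilon^3)$. Expanding along the segment gives
\begin{align*}
D^2U(Y)[\zeta,\zeta']&=D^2U(1)[\zeta,\zeta']+O(\epsilon^3),\\
DU(Y)[\zeta]&=DU(1)[\zeta]+D^2U(1)[\zeta_0,\zeta]+O(\epsilon^3).
\end{align*}
So every term is $O(\epsilon^3)$, which proves the second assertion.
\end{proof}

\subsection{Removing the slow modes}\label{sec:sym}
A real observable is \emph{symmetric} if it is unchanged when the state is rotated by a quarter turn. In that case $DU(1)[x_i]=0$, and the matrices $DU(1)[x_ix_j]$ and $D^2U(1)[x_i,x_j]$ are multiples of the identity. Put
\[
a(U)=\tfrac12DU(1)[x_1^2]+\tfrac12D^2U(1)[x_1,x_1],\qquad b(U)=\tfrac12DU(1)[x_1^2].
\]
These are the coefficients of $|\nabla h(0)|^2$ and $\Delta h(0)$ in the expansion of $U(\e^h)$ for slowly varying $h$. A symmetric observable is flat exactly when both vanish.

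A \emph{step at scale $r$} is a step with parameter $\vt'=\vt+2\log r$, and we write $\gamma_r$ for its $\gamma$. Thus $\gamma_r\downarrow0$ as $r\downarrow0$. Let $\sT_{r,\tau}$ be the step at scale $r$ with zoom $K$, duration $\tau$ and offset zero. Define
\[
\sR_rU(Z)=\E U(\sT_{r,1}Z),\qquad V_r(Z)=4\,\E\bigl[L(\sT_{r,1}Z)-L(\sT_{r,3/4}Z)\bigr],\qquad B(Z)=(\Delta\log P_1Z)(0).
\]

\begin{lem}\label{lem:RG}
There are an absolute constant $K\ge20$ and a number $r_0=r_0(\vt)\in(0,1)$ such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every step with zoom $K$ at a scale $r\le r_0$ has $K\gamma_r\le1$, and $[\sT^*U]_q\le K^{-1/2}[U]_q$ for all observables $U$.
\item Let $U$ be symmetric and $Kr\le r_0$. There are $\alpha,\beta\in\R$ such that $\widetilde U=U-\alpha V_r-\beta B$ is flat, $[\widetilde U]_q\le C[U]_q$, and
\[
|\alpha-2a(U)|+|\beta-b(U)+a(U)|\le C\gamma_r|a(U)|.
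\]
The observable $U^+=\sR_{Kr}\widetilde U$ is symmetric, and
\[
[U^+]_q\le K^{-5/2}[U]_q,\qquad |a(U^+)|+|b(U^+)|+|U^+(1)-U(1)|\le C\gamma_{Kr}[U]_q.
\]
\end{enumerate}
\end{lem}
\begin{proof}
We choose $K$ large and then $r_0$ small. Part (a) follows from Proposition~\ref{prop:contract}.

Both $B$ and $V_r$ are symmetric observables. By Lemma~\ref{lem:step}(a) and Lemma~\ref{lem:pert}, their seminorms are bounded independently of $K$. Direct computation gives $B(1)=0$, $a(B)=0$ and $b(B)=1$. If the steps in $V_r$ are replaced by their means, we get
\[
4\log\frac{P_{1+K^{-2}}Z(0)}{P_{3/4+K^{-2}}Z(0)},
\]
which vanishes at $Z=1$ and has $a=b=\frac12$. By \eqref{eq:small} and \eqref{eq:jet}, the numbers $V_r(1)$, $a(V_r)-\frac12$ and $b(V_r)-\frac12$ are therefore $O(K^C\gamma_r)$.

Take $\alpha=a(U)/a(V_r)$ and $\beta=b(U)-\alpha b(V_r)$. Then $\widetilde U$ is flat, and $[\widetilde U]_q\le C[U]_q$ with $C$ independent of $K$ once $r_0$ is small. Proposition~\ref{prop:contract} gives $[U^+]_q\le CK^{-27/10}[U]_q$, which is at most $K^{-5/2}[U]_q$ for large $K$. We now fix $K$ and absorb it into the constants. The map $\sP$ preserves linear functions and polynomials of degree at most two, so the last estimate follows from \eqref{eq:small}, \eqref{eq:jet} and the flatness of $\widetilde U$.
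\end{proof}

From now on $K$ and $r_0$ have these values, and we write $K'$ for other zooms. We also fix a time horizon $t_*\ge2$. Constants may now depend on $\vt$, $t_*$, $\sup|h_0|$, $\rho$ and $F$.

\section{Spatial averages}\label{sec:first}
The solution viewed from $(t,x)$ at scale $r$ is the measure $Z^r_{t,x}=Z_t(x+r\,\cdot)$, so that $h^r(t,x)=L(Z^r_{t,x})$. By \ref{Z1} and \ref{Z2},
\begin{equation}\label{eq:flow}
Z^{r/K'}_{t+\tau r^2,\,x+rx'}=\sT Z^r_{t,x},
\end{equation}
where $\sT$ is a step at scale $r$ with zoom $K'$, duration $\tau$ and offset $x'$, independent of $\cF_t$.

\begin{lem}\label{lem:N}
If $r\le r_0$ and $100r^2\le t\le t_*$, then $\|N(Z^r_{t,x})\|_{p/2}\le C$.
\end{lem}
\begin{proof}
Call the left side $n(r,t)$. If the pair $(Kr,t-K^2r^2)$ also satisfies the hypotheses, then \eqref{eq:flow} and Lemma~\ref{lem:step}(c) give
\[
n(r,t)\le C\,n(Kr,t-K^2r^2)^{9/10}.
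\]
If it does not, then $10\le\sqrt t/r\le C$. In that case $Z^r_{t,x}$ is obtained from $\e^{h_0(x+\sqrt t\,\cdot)}$ by one step at scale $\sqrt t$ with bounded zoom, and so $n(r,t)\le C$. The lemma follows by induction.
\end{proof}

We say that a random field $M(t,x)$ is a \emph{noise term of scale $r$ and size $A$} if $M(t,x)$ is $\cF_{t+2r^2}$-measurable and
\[
\E[M(t,x)\mid\cF_t]=0,\qquad |\E\,M(t,x)M(t,x+ry)|\le A^2\e^{-c|y|}.
\]
Values at times more than $2r^2$ apart are then orthogonal. Hence, over time intervals of length at most $t_*$,
\begin{equation}\label{eq:avg}
\Bigl\|\int M(t,x)\varphi(x)\,\dif x\Bigr\|_2\le CAr\|\varphi\|_{L^2},\qquad
\Bigl\|\iint M(t,x)\varphi(x)\,\dif x\,\dif t\Bigr\|_2\le CAr^2\|\varphi\|_{L^2}.
\end{equation}

\begin{lem}\label{lem:noise}
Let $U$ be real and smooth, $r\le r_0$ and $\tau\in[\frac34,\frac54]$. Put $Y(t,x)=U(Z^{r/K}_{t+\tau r^2,x})$. Then $M=Y-\E[Y\mid\cF_t]$ is, for $100r^2\le t\le t_*$, a noise term of scale $r$ and size $C\gamma_r^{1/2}[U]_q$.
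\end{lem}
\begin{proof}
Let $[U]_q=1$, $M_1=M(t,x)$ and $M_2=M(t,x+ry)$. By \eqref{eq:small} and Lemma~\ref{lem:N}, $\|M_i\|_2\le C\gamma_r$. Apply Lemma~\ref{lem:local} to the step in \eqref{eq:flow}, independently of $\cF_t$. Define $M_1'$ using $T'$ and $M_2''$ using $T''$. Given $\cF_t$, these variables are independent and centered, so
\[
\E M_1M_2=\E(M_1-M_1')M_2+\E M_1'(M_2-M_2'').
\]
By \eqref{eq:loc} and Lemma~\ref{lem:N}, this is $O(\gamma_r\e^{-c|y|^2})$.
\end{proof}

\begin{prop}\label{prop:first}
Let $U$ be a real observable and $r\le R\le r_0$. There is a constant $\bar U$, depending only on $U,r,R$ and $\vt$, such that for $102R^2\le t\le t_*$,
\[
\Bigl\|\int\bigl(U(Z^r_{t,x})-\bar U\bigr)\varphi(x)\,\dif x\Bigr\|_2\le C[U]_q\,(r/R)^{1/2}\bigl(\|\varphi\|_{L^1}+R\|\varphi\|_{L^2}\bigr).
\]
\end{prop}
\begin{proof}
Let $[U]_q=1$. Put $r_k=K^kr$ and $t_k=t-\sum_{i=1}^kr_i^2$, and let $k_*$ be the largest $k$ with $r_k\le R$. Define $U_0=U$ and $U_{k+1}=\sR_{r_{k+1}}U_k$. Then $[U_k]_q\le K^{-k/2}$ by Lemma~\ref{lem:RG}(a). By Lemma~\ref{lem:noise}, each difference
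\[
U_k(Z^{r_k}_{t_k,x})-U_{k+1}(Z^{r_{k+1}}_{t_{k+1},x}),\qquad k<k_*,
\]
is a noise term of scale $r_{k+1}$ and size $CK^{-k/2}$. By \eqref{eq:avg}, their total contribution is at most $C(rR)^{1/2}\|\varphi\|_{L^2}$. Take $\bar U=U_{k_*}(1)$. By \eqref{eq:size} and Lemma~\ref{lem:N}, the remaining term contributes at most $CK^{-k_*/2}\|\varphi\|_{L^1}$.
\end{proof}

The following consequence is essentially known from \cite{BCC26}. We need its uniformity in time and scale.

\begin{cor}\label{cor:H}
For $\eta\le r\le R\le r_0$ there is a constant $\kappa(\eta,r,R)$, independent of $t$ and $h_0$, such that for $102R^2\le t\le t_*$,
\begin{equation}\label{eq:cauchy}
\Bigl\|\int\bigl(h^\eta(t,x)-h^r(t,x)-\kappa(\eta,r,R)\bigr)\varphi(x)\,\dif x\Bigr\|_2\le C(r/R)^{1/2}\bigl(\|\varphi\|_{L^1}+R\|\varphi\|_{L^2}\bigr).
\end{equation}
The limit \eqref{eq:Hdef} exists uniformly on compact subsets of $(0,\infty)$, and $t\mapsto H_t(\varphi)$ is continuous in $L^2(\mathbf P)$ there.
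\end{cor}
\begin{proof}
For $s\in[1,2]$, the difference $h^{r'}-h^{\sqrt s\,r'}$ is the observable $\log P_1Z(0)-\log P_sZ(0)$ evaluated at $Z^{r'}_{t,x}$. Write $h^\eta-h^r$ as a sum of such differences along a geometric sequence of scales. Proposition~\ref{prop:first} then gives \eqref{eq:cauchy}.

Now fix a small $R$. Taking expectations with $h_0=0$ and $t=1$ shows that $\kappa(\eta,r,R)=\kappa_\eta-\kappa_r+O(r^{1/2})$. This gives the uniform convergence. For fixed small $r$, the variable $h^r(t,x)$ is continuous in probability by \ref{Z1}. It is also locally bounded in $L^4(\mathbf P)$, by Lemma~\ref{lem:step} applied to a single step from time zero. The continuity of $H_t(\varphi)$ follows.
\end{proof}

\section{The second-order Boltzmann--Gibbs principle}\label{sec:BG}
Define
\[
\mathscr A_{s,t}(\varphi)=2H_t(\varphi)-2H_s(\varphi)-\int_s^tH_u(\Delta\varphi)\,\dif u.
\]
The next theorem identifies the space-time average of an arbitrary symmetric observable to order $\delta^2$.

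\begin{thm}\label{thm:BG}
For each symmetric observable $U$ and each small $\delta$ there is a constant $c(U,\delta)$, depending otherwise only on $\vt$, such that as $\delta\downarrow0$,
\[
\frac1{\delta^2}\int_s^t\!\!\int\bigl(U(Z^\delta_{u,x})-c(U,\delta)\bigr)\varphi(x)\,\dif x\,\dif u-a(U)\mathscr A_{s,t}(\varphi)-b(U)\int_s^tH_u(\Delta\varphi)\,\dif u\longrightarrow0
\]
in $L^2(\mathbf P)$, and $c(U,\delta)-U(1)\to0$. Both limits are uniform over $[U]_{q}\le1$. The first is also uniform over $s<t$ in a compact subset of $(0,\infty)$.
\end{thm}
\begin{proof}
Put $r_k=K^k\delta$ and $u_k=u-\sum_{i=1}^kr_i^2$. Let $k_*$ be the largest $k$ with $r_k\le\delta^{1/10}$, and put $\bar\gamma=\gamma_{\delta^{1/10}}$, so that $\bar\gamma\to0$. Starting from $U_0=U$, use Lemma~\ref{lem:RG}(b) to define
\[
\widetilde U_k=U_k-\alpha_kV_{r_k}-\beta_kB,\qquad U_{k+1}=\sR_{r_{k+1}}\widetilde U_k,\qquad k<k_*.
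\]
Then $[U_k]_q\le K^{-5k/2}$, and
\begin{equation}\label{eq:coef}
\alpha_0=2a(U)+O(\bar\gamma),\quad\beta_0=b(U)-a(U)+O(\bar\gamma),\quad |\alpha_k|+|\beta_k|\le C\bar\gamma K^{-5k/2}\quad(k\ge1).
\end{equation}
Take $c(U,\delta)=U_{k_*}(1)$. By the same lemma, this is $U(1)+O(\bar\gamma)$.

By \eqref{eq:flow},
\[
B(Z^r_{u,x})=r^2\Delta h^r(u,x),\qquad V_r(Z^r_{u,x})=\E[I_r(u,x)\mid\cF_u],
\]
where $I_r(u,x)=4h^{r/K}(u+r^2,x)-4h^{r/K}(u+\frac34r^2,x)$. Telescoping, we get
\begin{align*}
U(Z^\delta_{u,x})-c(U,\delta)={}&U_{k_*}(Z^{r_{k_*}}_{u_{k_*},x})-U_{k_*}(1)+\sum_{k<k_*}\bigl(M_k(u_{k+1},x)+M_k'(u_k,x)\bigr)\\
&+\sum_{k<k_*}\bigl(\alpha_kI_{r_k}(u_k,x)+\beta_kr_k^2\Delta h^{r_k}(u_k,x)\bigr),
\end{align*}
where
\begin{align*}
M_k(u_{k+1},x)&=\widetilde U_k(Z^{r_k}_{u_k,x})-U_{k+1}(Z^{r_{k+1}}_{u_{k+1},x}),\\
M_k'(u_k,x)&=\alpha_k\bigl(V_{r_k}(Z^{r_k}_{u_k,x})-I_{r_k}(u_k,x)\bigr).
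\end{align*}
We multiply by $\delta^{-2}\varphi(x)$, integrate, and estimate the three groups of terms in $L^2(\mathbf P)$. Constants may depend on $\varphi$ and on the compact set of times.

By \eqref{eq:size} and Lemma~\ref{lem:N}, the first difference contributes at most
\[
C\delta^{-2}K^{-5k_*/2}\le C\delta^{-2}(\delta^{9/10})^{5/2}=C\delta^{1/4}.
\]

By Lemma~\ref{lem:noise}, $M_k$ is a noise term and $M_k'$ is a sum of two noise terms. Their scales are at most $Kr_k$ and their sizes are at most $C\bar\gamma^{1/2}K^{-5k/2}$. By \eqref{eq:avg}, they contribute at most
\[
C\bar\gamma^{1/2}\sum_k\delta^{-2}r_k^2K^{-5k/2}=C\bar\gamma^{1/2}\sum_kK^{-k/2}\le C\bar\gamma^{1/2}.
\]

For the last group, note that $r^{-2}\int_s^tI_r(u,x)\,\dif u$ is the average of $h^{r/K}(t+w,x)-h^{r/K}(s+w,x)$ over $w\in[\frac34r^2,r^2]$. The centering constant cancels in this difference, and it also vanishes against $\Delta\varphi$. By Corollary~\ref{cor:H}, the $k$th term therefore contributes
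\[
K^{2k}\Bigl[\alpha_k\bigl(H_t(\varphi)-H_s(\varphi)+o(1)\bigr)+\beta_k\Bigl(\int_s^tH_u(\Delta\varphi)\,\dif u+o(1)\Bigr)\Bigr],
\]
where the errors tend to zero in $L^2(\mathbf P)$ uniformly in $k<k_*$. By \eqref{eq:coef}, the terms with $k\ge1$ sum to $O(\bar\gamma)$. The term with $k=0$ is $a(U)\mathscr A_{s,t}(\varphi)+b(U)\int_s^tH_u(\Delta\varphi)\,\dif u+o(1)$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}
To apply Theorem~\ref{thm:BG}, we must replace $F(\delta\nabla H^\delta)$ by an observable. We work with the approximations
\[
G^\eta(t,x)=\delta\nabla\bigl(\rho^\delta*h^\eta(t,\cdot)\bigr)(x)
\]
and prove bounds that are uniform in $\eta$. Throughout, $\delta\le r_0$. We claim that
\begin{equation}\label{eq:G}
\|G^\eta(t,x)-G^r(t,x)\|_8\le C(r/\delta)^c\qquad\text{for }\eta\le r\le\delta/20\text{ and }\delta^2\le t\le t_*.
\end{equation}
Indeed, the test function $\varphi=\delta\nabla\rho^\delta(x-\cdot)$ has integral zero, and $\|\varphi\|_{L^1}+\delta\|\varphi\|_{L^2}\le C$. Split $h^\eta-h^r$ as in the proof of Corollary~\ref{cor:H}, with $R=\delta/20$. The term at scale $r'$ contributes $O((r'/\delta)^{1/2})$ in $L^2$. It contributes $O(1)$ in $L^{16}$, by \eqref{eq:size} and Lemma~\ref{lem:N}. Interpolating and summing gives \eqref{eq:G}. In particular, $G^\eta\to\delta\nabla H^\delta$ in $L^8(\mathbf P)$ as $\eta\downarrow0$.

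\begin{lem}\label{lem:W}
Let $d\ge1$, $\eta=K^{-d}\delta$ and $\tau_d=\sum_{k=0}^{d-1}K^{-2k}$. There is a symmetric observable $W$, independent of $h_0$, for which the following hold uniformly in $d$ and $\delta$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $[W]_{1000}\le C$.
\item $|W(1)-F(0)|+|a(W)-\frac14\Delta F(0)|+|b(W)|\le C\gamma_\delta^c$.
\item For $100\delta^2\le t\le t_*-2\delta^2$, the field $M(t,x)=F(G^\eta(t+\tau_d\delta^2,x))-W(Z^\delta_{t,x})$ is a noise term of scale $\delta$ and size $C\gamma_\delta^c$.
\end{enumerate}
\end{lem}
\begin{proof}
For $|x'|\le1$, repeated use of \eqref{eq:flow} gives
\[
h^\eta(t+\tau_d\delta^2,x+\delta x')=\Phi_{x'}(Z^\delta_{t,x}),\qquad \Phi_{x'}(Z)=L(\sT_d\cdots\sT_1Z).
\]
Here $\sT_1,\dots,\sT_d$ are independent steps of duration one and zoom $K$, at the scales $\delta,\delta/K,\dots$. The first has offset $x'$ and the others have offset zero. Define
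\[
\cG(Z)=\int(\nabla\rho)(-x')\,\Phi_{x'}(Z)\,\dif x',\qquad W(Z)=\E F(\cG(Z)).
\]
Then $G^\eta(t+\tau_d\delta^2,x)=\cG(Z^\delta_{t,x})$, and so $\E[M(t,x)\mid\cF_t]=0$. Since $\int\nabla\rho=0$, we have $\cG(\lambda Z)=\cG(Z)$. The symmetry of $W$ follows from that of $\rho$, $F$ and the law of the flow.

\emph{Smoothness.} By Lemma~\ref{lem:pert}, $\Lambda_k=\sT_k^*L-L$ is an $L^8$-valued observable with $[\Lambda_k]_{300}\le C$. We have
\begin{equation}\label{eq:series}
\Phi_{x'}(Z)=L(\sT_1Z)+\sum_{k=2}^d\Lambda_k(\sT_{k-1}\cdots\sT_1Z).
\end{equation}
By Lemma~\ref{lem:RG}(a), the $k$th term has seminorm at most $CK^{-k/2}$. Hence $[\Phi_{x'}]_{300}\le C$ and $[\cG]_{300}\le C$.

The variable $\cG(1)$ has the law of $G^\eta(\tau_d\delta^2,0)$ for $h_0=0$. For $K'\ge20$, put $r=\eta\vee(\delta/K')$. By \eqref{eq:G}, replacing $G^\eta$ by $G^r$ costs $CK'^{-c}$. The field $h^r(\tau_d\delta^2,\cdot)$ comes from the state $1$ by a single step at scale $\delta$, with duration $\tau_d$ and zoom at most $K'$. So \eqref{eq:small} applies, and
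\begin{equation}\label{eq:G1}
\|\cG(1)\|_8\le C\inf_{K'\ge20}\bigl(K'^{-c}+K'^C\gamma_\delta\bigr)\le C\gamma_\delta^c.
\end{equation}
By \eqref{eq:size}, it follows that $\|\cG(Z)\|_8\le CN(Z)^{301}$. Each derivative of $F(\cG)$ of order at most three is bounded by a sum of products of at most three factors, each of which is $1+|\cG|$ or a derivative of $\cG$. This proves (a).

\emph{The coefficients.} We first show that
\begin{equation}\label{eq:DG}
\|D\Phi_{x'}(1)[x_1]-x_1'\|_8\le C\gamma_\delta^{1/2}.
\end{equation}
Truncating \eqref{eq:series} after $k<d$ terms changes the derivative by $O(K^{-k/2})$, and leaves $L(\sT_k\cdots\sT_1Z)$. By the argument above, all the maps $Z\mapsto L(\sT_k\cdots\sT_jZ)$ have bounded seminorms. We may therefore use \eqref{eq:jet} to replace $\sT_1,\dots,\sT_k$ by their means, one at a time, at a cost of $O(\gamma_\delta)$ each. Along the way the direction remains an affine function with bounded coefficients and with value $x_1'$ at the origin. Choosing $k$ of order $|\log\gamma_\delta|$, or $k=d$ if this is smaller, gives \eqref{eq:DG}.

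Integrating in $x'$, we find that $D\cG(1)[x_1]$ is within $C\gamma_\delta^{1/2}$ of the first coordinate vector in $L^8$. By symmetry, $\nabla F(0)=0$ and $\nabla^2F(0)=\frac12\Delta F(0)\,\mathrm{Id}$. The chain rule and \eqref{eq:G1} now give
\[
DW(1)[x_1^2]=O(\gamma_\delta^c),\qquad D^2W(1)[x_1,x_1]=\tfrac12\Delta F(0)+O(\gamma_\delta^c),
\]
and also $W(1)=F(0)+O(\gamma_\delta^c)$. This proves (b).

\emph{The noise term.} Again let $r=\eta\vee(\delta/K')$, and let $M^r$ be $F(G^r(t+\tau_d\delta^2,x))$ minus its conditional expectation given $\cF_t$. By Lemma~\ref{lem:N}, the bound on $\cG$ and \eqref{eq:G}, both $G^\eta$ and $G^r$ are bounded in $L^8$. Since $|F(w)-F(w')|\le C(|w|+|w'|)|w-w'|$, we get
\[
\|M-M^r\|_2\le CK'^{-c}.
\]
The variable $G^r$ is an integral over offsets of $L(\sT Z^\delta_{t,x})$, where the steps $\sT$ share a single map $T$ and have zoom at most $K'$. Using \eqref{eq:small} and \eqref{eq:loc} as in the proof of Lemma~\ref{lem:noise}, we obtain
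\[
\|M^r\|_2\le CK'^C\gamma_\delta,\qquad |\E\,M^r(t,x)M^r(t,x+\delta y)|\le CK'^C\e^{-c|y|^2}.
\]
Optimizing the first bound over $K'$ gives $\|M\|_2\le C\gamma_\delta^c$. Taking $K'=20\e^{|y|}$ in the second gives $|\E\,M(t,x)M(t,x+\delta y)|\le C\e^{-c|y|}$. The geometric mean of the two resulting covariance bounds proves (c).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:F}]
Take $t_*>t+2$. Apply Theorem~\ref{thm:BG} to $W$ on the interval $[s-\tau_d\delta^2,t-\tau_d\delta^2]$. By Lemma~\ref{lem:W}, \eqref{eq:avg} and the continuity of $H$,
\[
\sup_{d\ge1}\,\Bigl\|\int_s^t\!\!\int\frac{F(G^\eta(u,x))-c(W,\delta)}{\delta^2}\,\varphi(x)\,\dif x\,\dif u-\frac{\Delta F(0)}4\mathscr A_{s,t}(\varphi)\Bigr\|_2\longrightarrow0
\]
as $\delta\downarrow0$. Moreover $c(W,\delta)\to F(0)$ uniformly in $d$. For fixed $\delta$, let $c_\delta$ be a limit point of $c(W,\delta)$ as $d\to\infty$. It does not depend on $h_0$, $s$, $t$ or $\varphi$. Since $G^\eta\to\delta\nabla H^\delta$ in $L^8(\mathbf P)$, uniformly in $(u,x)$, Theorem~\ref{thm:F} follows. Theorem~\ref{thm:main} is a special case.
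\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
We have $\delta^2C_\delta=c_\delta\to0$. Take $\varphi\ge0$ with integral one. Taking expectations in Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:CE}
C_\delta=\E\int_1^2\!\!\int|\nabla H^\delta(u,x)|^2\varphi(x)\,\dif x\,\dif u+O(1).
\end{equation}
Let $h_0=0$, so that $H$ is stationary in space. If $C_\delta$ were bounded along a sequence, Fatou's lemma would show that $\nabla H_u$ is almost surely locally square integrable for some $u$. But $H_u$ is almost surely not a function, by \cite[Proposition 1.5]{BCC26}. So $C_\delta\to\infty$.

Now let $\vt'=\vt+2\log\lambda$ with $\lambda<1$. By \ref{Z2}, the process $H(\lambda^2t,\lambda x)$ has, up to an additive constant, the law of the process with parameter $\vt'$. Comparing the two equations gives $C^{\vt'}_\delta=\lambda^2C^\vt_{\lambda\delta}+o(1)$. If $C^\vt_\delta-C^{\vt'}_\delta$ were bounded, we would have $c_\delta-c_{\lambda\delta}=O(\delta^2)$. Summing along the scales $\lambda^k\delta$ would give $c_\delta=O(\delta^2)$, which contradicts $C_\delta\to\infty$.
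\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:burgers}]
The equation is \eqref{eq:main} with $\varphi=-\divg\psi$, which has integral zero. For the initial condition, let $K'\ge20$ and $r=\sqrt t/K'$. Using \eqref{eq:cauchy} with $R=\sqrt t/20$, and then \eqref{eq:small} for one step from time zero, we get
\[
\Bigl\|H_t(\varphi)-\int\varphi\log P_{t+r^2}\e^{h_0}\Bigr\|_2\le C_\varphi\bigl(K'^{-1/2}+K'^C\gamma_{\sqrt t}\bigr).
\]
Let $t\downarrow0$ and then $K'\to\infty$. The laws for different $\vt$ are distinct by \eqref{eq:CE} and Corollary~\ref{cor:C}. For $h_0=0$, the field $H_t$ is almost surely not constant by \cite[Proposition 1.5]{BCC26}.
\end{proof}

\section{Technical proofs}\label{sec:tech}

\subsection{Proof of Lemma~\ref{lem:two}}\label{sec:twosided}
By monotonicity we may take $\vt=\vt_0$. By the shear invariance in \ref{Z2} we may assume that $I$ and $J$ are centered at the origin, at the cost of the factor $C\sup_{I\times J}p_\tau$. Put $u_t^I=\mathcal Q_t(\mathbf 1_I/|I|)^{\otimes n}$. Then $\|u^I_t\|_{L^1}$ is the $n$th moment of the martingale $\sZ_{0,t}(I\times\R^2)/|I|$. By \ref{Z4} and time reversal, it is at most $A:=C\ell_I^{-na}$ for $t\le1$.

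We upgrade this to an $L^2$ bound. By \ref{Z3}, there is $t_0<\frac18$ such that $\|\mathcal Q_t-P_t^{\otimes n}\|\le2^{-n/2-1}$ for $t\le t_0$. Also $\|P_t^{\otimes n}\|_{L^1\to L^2}\le Ct^{-n/2}$. Hence $f(t)=t^{n/2}\|u^I_t\|_{L^2}$ satisfies
\[
f(2t)\le CA+\tfrac12f(t),\qquad t\le t_0.
\]
Since $f$ is bounded near zero, this gives $f(t_0)\le CA$, and so $\|u^I_{\tau/2}\|_{L^2}\le CA$. Finally,
\[
\E\,\sZ_{0,\tau}(I\times J)^n=|I|^n|J|^n\langle u^I_{\tau/2},u^J_{\tau/2}\rangle\le C|I|^n|J|^n(\ell_I\ell_J)^{-na}.\qed
\]

\subsection{Proof of Lemma~\ref{lem:step}}\label{sec:step}
Put $d_0=\nu_0$ and $d_j=\nu_j-\nu_{j-1}$. Then
\[
\|d_j\|_{L^1(Q)}\le\|d_j\|_{L^2(Q)}\le2^{\sigma j/4}|\nu|_Q,
\]
and $\|d_j\|_{L^1(Q)}\le2\nu(Q)$ if $\nu$ is a state. For $j\ge1$, the function $d_j$ has mean zero on each dyadic square of side $2^{1-j}$. It follows that $|\int_Qg\,\dif\nu|\le C\|g\|_{\mathcal C^1(Q)}|\nu|_Q$. The upper bound in (a) now follows from $\frac15|z-u|^2\ge\frac16|z|^2-|u|^2$. The lower bound follows from $p_s(u-y)\ge c\,\e^{-|z_Q|^2}$ for $y\in Q$ and $|u|\le2$. Since $K\ge8$, part (a) implies the bound on $\sP$ in (b).

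\emph{One cell and one square.} Let $J$ be a square of side $\ell\le1$, and put
\[
X_j=|J|^{-1}\,(T-P_\tau)(d_j\mathbf 1_Q)(J).
\]
Lemma~\ref{lem:two} and the triangle inequality give
\begin{equation}\label{eq:high}
\|X_j\|_{2p}\le C(2^j/\ell)^{\sigma/8}\,\e^{-\dist(Q,J)^2/(2\tau)}\|d_j\|_{L^1(Q)}.
\end{equation}
For the second moment, use \eqref{eq:var} with $f=d_j\mathbf 1_Q$ and $g=\mathbf 1_J/|J|$. One of $s_1,s_2,s_3$ is at least $\tau/3$. Bounding the corresponding factor in $L^\infty$, we see that the spatial integral is at most
\[
C\|P_{s_1/2}f\|_{L^2}^2\,(s_3+\ell^2)^{-1}.
\]
By duality and the Poincar\'e inequality on dyadic squares,
\begin{equation}\label{eq:haar}
\|P_sf\|_{L^2}^2\le C\bigl(1\wedge4^{-j}s^{-1}\bigr)\|f\|_{L^2}^2\le C2^{-j}s^{-1/2}\|f\|_{L^2}^2,\qquad s\le2.
\end{equation}
Also $(s_3+\ell^2)^{-1}\le\ell^{-\sigma/4}s_3^{\sigma/8-1}$. The remaining time integral is a Dirichlet integral:
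\[
\int\limits_{s_1+s_2+s_3=\tau}\!\!s_1^{-1/2}\,\mathsf j(s_2)\,s_3^{\sigma/8-1}\,\dif s
=C\int_0^\infty\frac{\e^{\vt'u}\,\tau^{u+\sigma/8-1/2}}{\Gamma(u+\sigma/8+1/2)}\,\dif u\le\frac C{1+|\vt'|}.
\]
Therefore
\begin{equation}\label{eq:low}
\|X_j\|_2\le C(1+|\vt'|)^{-1/2}\,2^{-j/2}\ell^{-\sigma/8}\|d_j\|_{L^2(Q)}.
\end{equation}
Since $\sigma\le1/p$, we have $\|X_j\|_p\le\|X_j\|_{2p}^{1-\sigma}\|X_j\|_2^\sigma$. When we insert \eqref{eq:high} and \eqref{eq:low}, the total exponent of $2^j$ is at most $\frac\sigma8+\frac\sigma4-\frac\sigma2<0$. Summing over $j$ gives
\begin{equation}\label{eq:cell}
\sum_j\|X_j\|_p\le C\gamma\,\ell^{-\sigma/8}\,\e^{-(1-\sigma)\dist(Q,J)^2/(2\tau)}A_Q,
\end{equation}
where we may take $A_Q=|\nu|_Q$ in general, and $A_Q=\nu(Q)^{1-\sigma}|\nu|_Q^\sigma$ if $\nu$ is a state.

\emph{The definition of $T$.} We define $T\nu=\sum_Q\lim_jT(\nu_j\mathbf 1_Q)$. By \eqref{eq:cell}, this converges in $L^p(\mathbf P)$ with respect to each local norm $|\cdot|_{Q'}$. A bound on these norms prevents mass from concentrating near lines, so $T$ maps states to positive measures.

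We get the same limit if $\nu_j\mathbf 1_Q$ is replaced by $P_a(\nu\mathbf 1_Q)$ with $a\downarrow0$. Indeed, after $P_s$ is applied, the difference of the two approximations tends to zero in $L^2$, and it is bounded there by $Cs^{-1/4}|\nu|_Q$ because of \eqref{eq:haar}. So \eqref{eq:var} and dominated convergence apply. Distant cells are controlled by the first moment. Thus $T$ does not depend on the dyadic grid, and \ref{Z1} shows that $Z_t$ evolves by these maps.

\emph{Positive moments.} A dyadic square of side $2^{-i}$ in a cell $Q'$ corresponds, before the zoom, to a square $J$ of side $2^{-i}/K$ near $x+z_{Q'}/K$. We have $(1-\sigma)/(2\tau)>\frac13$ and
\begin{equation}\label{eq:gauss}
\tfrac13|z-u|^2\ge\tfrac14|z|^2-|u|^2.
\end{equation}
So the exponential in \eqref{eq:cell} is at most $C\exp(-|z_Q|^2/4+|z_{Q'}|^2/64)$. By Minkowski's inequality, we may sum over $i$ and $Q'$ with the weights $2^{-\sigma i/4}\e^{-|z_{Q'}|^2/8}$. This gives
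\[
\bigl\|\vn{\sT\nu-\sP\nu}\bigr\|_p\le CK\gamma\sum_Q\e^{-|z_Q|^2/4}A_Q,
\]
which proves (b). For a state $Z$, we similarly have $\vn{\sP Z}\le C\sum_Q\e^{-|z_Q|^2/4}A_Q$. If $m(Z)=1$, then $Z(Q)\le\e^{|z_Q|^2}$ and $Z(Q)\le|Z|_Q\le\e^{|z_Q|^2/8}N(Z)$. Hence
\[
A_Q\le Z(Q)^{1/8}|Z|_Q^{7/8}\le\e^{15|z_Q|^2/64}N(Z)^{7/8}.
\]
Since $\frac{15}{64}<\frac14$, the first bound in (c) follows.

\emph{Negative moments.} Since $m(Z)=1$, there is a cell $Q$, with center $z$, such that $Z(Q)\ge c\,\e^{3|z|^2/4}$. For this cell, $|Z|_Q\le CN(Z)Z(Q)$. Let $X$ be the mass that $\sT(Z\mathbf 1_Q)$ gives to the central cell, so that $X\le m(\sT Z)$. We have
\[
\E X\ge c\,\e^{-|z|^2/(2\tau)-C|z|}Z(Q).
\]
By \eqref{eq:cell},
\[
\|X\|_2/\E X\le C(1+K\gamma)\,\e^{\sigma|z|^2+C|z|}N(Z)^\sigma.
\]
Lemma~\ref{lem:neg} now gives
\[
\|X^{-1}\|_p\le C(1+K\gamma)^{p+1}N(Z)^{\sigma(p+1)}\exp\Bigl\{\bigl(\tfrac23-\tfrac34+\sigma(p+1)\bigr)|z|^2+C|z|\Bigr\}.
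\]
Since $\sigma(p+1)<\frac1{1000}$, the exponential is bounded. This proves the second bound in (c).\qed

\subsection{Proof of Lemma~\ref{lem:local}}
We may assume that $|y|$ is large. In the mollified equation of \ref{Z2}, let $\Pi$ be the half-plane of points closer to $0$ than to $y$. Obtain $\dot W'$ by resampling $\dot W$ outside $\Pi$, and $\dot W''$ by independently resampling it inside $\Pi$. These two noises are independent of each other. Pass to a joint subsequential limit $(\sZ,\sZ',\sZ'')$ of the three fundamental solutions.

Let $\varpi(w,u)$ be the probability that a Brownian bridge of duration $\tau$ from $w$ to $u$ visits the complement of the disc $\{|\cdot|\le|y|/3\}$. For small $\eps$, paths that stay in this disc have the same Feynman--Kac weight under $\dot W$ and $\dot W'$. Total variation is lower semicontinuous, so Fatou's lemma gives
\[
\E|\sZ_{0,\tau}-\sZ'_{0,\tau}|(\dif w,\dif u)\le2p_\tau(u-w)\,\varpi(w,u)\,\dif w\,\dif u.
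\]
If $|u|\le|y|/10$ and $|w|\le|y|/5$, then $\varpi\le C\e^{-c|y|^2}$. Otherwise $|u|$ or $|u-w|$ is at least $|y|/10$. In every case, \eqref{eq:gauss} and $1/(2\tau)\ge\frac25$ give
\[
p_\tau(u-w)\,\varpi(w,u)\le C\exp\bigl(-c|y|^2-\tfrac14|w|^2+2|u|^2\bigr).
\]
Consequently, the average of $\sT Z-\sT'Z$ over a dyadic square of side $2^{-i}$ in a cell $Q'$ has $L^1(\mathbf P)$ norm at most
\[
C\e^{-c|y|^2+|z_{Q'}|^2/16}\vn{Z}.
\]
By \eqref{eq:cell}, its $L^p(\mathbf P)$ norm is at most $CK2^{\sigma i/8}\e^{|z_{Q'}|^2/16}\vn{Z}$. We interpolate to $L^{16}(\mathbf P)$ and sum over $i$ and $Q'$ as before. The argument for $T''$ is the same.\qed

\end{document}
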